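\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newenvironment{remarks}{\par\smallskip\noindent\emph{Remarks.}\begin{itemize}}{\end{itemize}}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\pO}{\partial\Omega}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title[The Sabine law for convex obstacles]{The Quantum Sabine Law for Convex Obstacles:\\ Time Averages and Eyring's Formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

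\begin{document}
\begin{abstract}
We prove a quantum Sabine law for transmission problems in arbitrary convex domains with $C^{1,\alpha}$ boundary. Resonances are confined to a band determined by long time averages of the reflection loss along billiard rays, gliding rays included. Off this band the resolvent obeys the nontrapping estimate. For smooth strictly convex transparent obstacles, the band lies inside the one found by Galkowski and can be smaller by an arbitrarily large factor. For transparent obstacles without a Brewster angle, we also show that the resonances in the band obey Weyl's law, that their mean decay rate is given by Eyring's formula, and that almost all of them have this decay rate when the billiard is ergodic. The last statement applies to the dielectric stadium.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A wave in a concert hall or a dielectric cavity loses part of its amplitude whenever it meets the wall. Sabine's principle predicts that its decay rate is the average of these losses along a billiard trajectory. Galkowski \cite{G1} turned this prediction into bounds on the imaginary parts of scattering resonances. His theorem requires a smooth boundary with positive curvature, and it averages over a fixed number of reflections. Near glancing, a fixed number of reflections takes almost no time, so the resulting bounds depend on the pointwise extremes of the curvature.

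In this paper we replace these averages by time averages, remove the assumptions of smoothness and strict convexity, and describe how the resonances are distributed inside the resulting band.

Throughout, $\Omega\Subset\R^d$, $d\ge2$, is open and convex, with $C^{1,\alpha}$ boundary for some $0<\alpha\le1$ and outward unit normal $\nu$. We identify $\eta\in T_x^*\pO$ with a vector orthogonal to $\nu(x)$, take $\sqrt{-1}=i$, and put
$$X:=\overline\Omega\times S^{d-1},\qquad Y:=\{(x,\eta)\in T^*\pO:|\eta|\le1\},\qquad\sigma:=\sqrt{1-|\eta|^2}.$$

Here is the heuristic. A wall of impedance $Z(x,\eta)$ turns a wave packet with momentum $\xi_+=\eta+\sigma\nu$ into one with momentum $\xi_-=\eta-\sigma\nu$, and multiplies its amplitude by $r=(\sigma-Z)/(\sigma+Z)$. The logarithmic loss \emph{per unit of momentum transferred to the wall} is therefore
\begin{equation}\label{e:w}
w:=\frac{-\log|r|}{2\sigma}=\frac1{4\sigma}\log\Big(1+\frac{4\sigma\Re Z}{|Z-\sigma|^2}\Big).
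\end{equation}
In our problems $Z$ is continuous, $\Re Z\ge0$, and $Z\neq0$ when $|\eta|=1$. Hence $w$ extends to a continuous function $Y\to[0,\infty]$, equal to $\Re(1/Z)$ at glancing. The total loss along a trajectory should be $\int w\,|d\xi|$, an expression in which no curvature appears. To treat reflection and gliding together, we let the momentum run along the segment from $\xi_+$ to $\xi_-$ while the position waits.

\begin{defin}\label{d:ray}
A \emph{ray} is a Lipschitz curve $(x,\xi):[0,S]\to\overline\Omega\times\{|\xi|\le1\}$ such that, for some measurable $\theta:[0,S]\to[0,1]$ and almost everywhere,
$$\dot x=\theta\xi,\qquad\dot\xi=-(1-\theta)\nu(x),\qquad|\xi|=1\text{ where }\theta>0,\qquad x\in\pO\text{ where }\theta<1.$$
Its \emph{length} is $\ell=\int|\dot x|\,ds$ and its \emph{loss} is $\mc L=\int w(x,\xi_T)|\dot\xi|\,ds$, where $\xi_T$ is the tangential part of $\xi$. Taking limits over all rays, we set
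$$\gamma_-:=\liminf_{\ell\to\infty}\mc L/\ell,\qquad\gamma_+:=\limsup_{\ell\to\infty}\mc L/\ell.$$
\end{defin}

We first state our results for transparent obstacles, and then give the general theorem.

\subsection{Transparent obstacles}
Let $0<c\ne1$ and $\aleph>0$. A number $\lambda$ is a resonance if there is a nonzero solution of
\begin{equation}\label{e:transparent}
\begin{cases}
(-\Delta-\lambda^2)u_1=0&\text{in }\Omega,\\
(-c^{-2}\Delta-\lambda^2)u_2=0&\text{in }\R^d\setminus\overline\Omega,\\
u_1=u_2,\quad\partial_\nu u_1=\aleph\partial_\nu u_2&\text{on }\pO,\\
u_2\text{ is $c\lambda$-outgoing}.
\end{cases}
\end{equation}
We have normalized the speed in $\Omega$ to be one, so the spectral parameter of \cite{G1} is our $c\lambda$. The impedance is $Z=\aleph\sqrt{c^2-|\eta|^2}$.

Suppose for a moment that $\pO$ is smooth and its second fundamental form $Q$ is positive. Let $\mathfrak r_N$ be the ratio $\mc L/\ell$ for $N$ consecutive chords, each followed by its reflection, and let
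$$\gamma_-^G:=\sup_N\inf\mathfrak r_N,\qquad\gamma_+^G:=\inf_N\sup\mathfrak r_N.$$
Then \cite[Theorem 1]{G1} says that, for all $K,\e>0$, resonances with $\Im\lambda\ge-K\log\Re\lambda$ and $\Re\lambda$ large satisfy $\gamma_-^G-\e\le-\Im\lambda\le\gamma_+^G+\e$.

\begin{theorem}\label{t:band}
Let $\Omega$ be convex with $C^{1,\alpha}$ boundary. For all $K,\e>0$ there is $\lambda_0$ such that every resonance of \eqref{e:transparent} with $\Re\lambda\ge\lambda_0$ and $\Im\lambda\ge-K$ satisfies
$$\gamma_--\e\le-\Im\lambda\le\gamma_++\e.$$
If $R_{\rm in}$ and $R_{\rm out}$ are the inradius and circumradius of $\Omega$, then
\begin{equation}\label{e:explicit}
\frac{\min w}{R_{\rm out}}\le\gamma_-\le\gamma_+\le\frac{\max w}{R_{\rm in}}.
\end{equation}
If $\pO$ is smooth and $Q>0$, then $K$ may be replaced by $K\log\Re\lambda$, and
\begin{equation}\label{e:compare}
\gamma_-^G\le\min\big(\gamma_-,\min_{S^*\pO}wQ\big),\qquad\gamma_+^G\ge\max\big(\gamma_+,\max_{S^*\pO}wQ\big).
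\end{equation}
\end{theorem}

\begin{remarks}
\item We have $\min w>0$ exactly when $c>1$. We have $\max w<\infty$ exactly when there is no Brewster angle, that is, when
\begin{equation}\label{e:noBrewster}(c-1)(\aleph c-1)>0.\end{equation}
This includes $\aleph=1$ with any $c\ne1$.
\item The gain over \cite{G1} can be arbitrarily large. Let $c>1$ and $\aleph c>1$. Take smooth strictly convex domains with $B(0,1)\subset\Omega_n\subset B(0,1+\frac1n)$, $\min Q\to0$ and $\max Q\to\infty$. Then $\gamma_-^G\to0$ and $\gamma_+^G\to\infty$ by \eqref{e:compare}. By \eqref{e:explicit}, our band lies within $o(1)$ of $[\min w,\max w]\Subset(0,\infty)$, which is the band of the unit ball.
\item For $c>1$, Cardoso--Popov--Vodev \cite{CPV1} obtained a resonance free strip for smooth strictly convex obstacles. Moiola--Spence \cite{MS} obtained one for star-shaped Lipschitz obstacles when $c^{-2}\le\aleph\le1$. Theorem \ref{t:band} gives a strip of dynamically determined width for every convex $C^{1,\alpha}$ obstacle and every $\aleph$.
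\end{remarks}

We next look inside the band. Assume \eqref{e:noBrewster}. Let $dq$ be the Liouville probability measure on $X$, and let $\Gamma(q)\in[\gamma_-,\gamma_+]$ be the limit of $\mc L/\ell$ along the billiard trajectory of $q$. It exists almost everywhere (see Section \ref{s:billiard}), and its mean is Eyring's decay rate \cite{Ey},
\begin{equation}\label{e:eyring}
\bar\gamma:=\int\Gamma\,dq=\frac{|\pO|}{|\Omega|\,|S^{d-1}|}\int_{|\eta|<1}\log\frac1{|r(\eta)|}\,d\eta .
\end{equation}

\begin{theorem}\label{t:stat}
Let $\Omega$ be convex with $C^{1,\alpha}$ boundary, assume \eqref{e:noBrewster}, and fix $K>\gamma_+$. Let $\Lambda(k)$ be the resonances of \eqref{e:transparent} with $1\le\Re\lambda\le k$ and $\Im\lambda\ge-K$, repeated according to multiplicity. Then, as $k\to\infty$,
$$\#\Lambda(k)\sim\frac{|B(0,1)|\,|\Omega|}{(2\pi)^d}k^d,\qquad\frac1{\#\Lambda(k)}\sum_{\lambda\in\Lambda(k)}(-\Im\lambda)\to\bar\gamma .$$
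Moreover, for every convex $F:\R\to\R$,
$$\limsup_{k\to\infty}\frac1{\#\Lambda(k)}\sum_{\lambda\in\Lambda(k)}F(-\Im\lambda)\le\int F(\Gamma)\,dq .$$
In particular, if the billiard flow is ergodic and $\e>0$, then all but $o(k^d)$ elements of $\Lambda(k)$ satisfy $|\Im\lambda+\bar\gamma|<\e$.
\end{theorem}

\begin{remarks}
\item The stadium is convex, $C^{1,1}$ and ergodic \cite{Bun}, so the last statement applies to it. For the physics of such cavities see \cite{BDS,NS}.
\item For smooth strictly convex obstacles and a restricted range of $\aleph$, the Weyl law is due to Cardoso--Popov--Vodev \cite{CPV2}, who also estimate the remainder. For interior damping on a closed manifold, the mean value and concentration theorems are due to Sj\"ostrand \cite{Sj2}. Galkowski conjectured a space-averaged Sabine law for thin barriers in \cite[Section 5.1]{G2}. Theorem \ref{t:stat} proves its counterpart for transparent obstacles.
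\end{remarks}

\subsection{The general setup}
Let $c>0$, $\aleph\ge0$ and $a\in C(\pO;\mathbb C)$ with $\Re a\ge0$. Consider
\begin{equation}\label{e:general}
\begin{cases}
(-\Delta-\lambda^2)u_1=f&\text{in }\Omega,\\
(-c^{-2}\Delta-\lambda^2)u_2=f&\text{in }\R^d\setminus\overline\Omega,\\
u_1=u_2,\quad\partial_\nu u_1-\aleph\partial_\nu u_2=i\lambda au_1&\text{on }\pO,\\
u_2\text{ is $c\lambda$-outgoing}.
\end{cases}
\end{equation}
If $\aleph=0$, the exterior is deleted from the problem, and all statements about it below are to be ignored. Put $Z:=\aleph\sqrt{c^2-|\eta|^2}+a(x)$ and assume
\begin{equation}\label{e:lop}\sigma+Z\ne0\quad\text{on }T^*\pO.\end{equation}
This holds for each of the three models in \cite{G1}: transparent obstacles; delta potentials of strength $\lambda V(x)$ with $V>0$ (take $c=\aleph=1$, $a=iV$); and boundary stabilization (take $\aleph=0$, $a>0$).

\begin{theorem}\label{t:general}
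Let $\Omega\Subset B(0,R_0)$ be convex with $C^{1,\alpha}$ boundary and assume \eqref{e:lop}. For all $K,\e>0$ there are $C,\lambda_0$ with the following property. If
$$\Re\lambda\ge\lambda_0,\qquad|\Im\lambda|\le K,\qquad\dist(-\Im\lambda,[\gamma_-,\gamma_+])\ge\e,$$
then \eqref{e:general} has a unique solution for each $f\in L^2_{\rm comp}(B(0,R_0))$, and
$$\|u\|_{L^2(B(0,R_0))}\le C|\lambda|^{-1}\|f\|_{L^2}.$$
\end{theorem}

\begin{remarks}
\item The power $|\lambda|^{-1}$ is that of the free resolvent. The estimate in \cite[Theorem 4]{G1} allows an unspecified polynomial loss.
\item For boundary stabilization in smooth domains, bounds by time averages go back to Koch--Tataru \cite{KT}.
\item We do not treat the pseudodifferential coefficients, weaker delta potentials, or Airy bands of \cite[Theorems 2 and 4]{G1}. Nor do we claim that resonances approach both edges of the band in every domain.
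\end{remarks}

\subsection{Outline of the proof}
We argue by contradiction using defect measures, as in \cite{Bur}. Earlier treatments of such measures at a boundary \cite{GL,Mi,BDL} use at least bounded curvature, which we do not have. We magnify the solution by $h^{-1}\approx\Re\lambda$ around each boundary point instead. A convex Morawetz weight shows that the magnified solutions grow at most polynomially. On average over the boundary, they converge to superpositions of plane waves for a flat interface. This gives a transport equation that involves only $\nu$ and $r$ and remains valid at glancing. Theorem \ref{t:general} follows by testing it against an escape function.

For Theorem \ref{t:stat}, we use the resolvent bound on both sides of the band to show that most wave packets are close to the span of the resonant states. This bounds the number of resonances from below. For the upper bounds, we give the span a norm that averages in time, write the sum of the decay rates as a trace, and estimate the trace by following one wave packet at a time.

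\subsection{Organization of the paper}
Section \ref{s:prelim} fixes the semiclassical setting and Section \ref{s:billiard} treats the dynamics. Section \ref{s:boundary} derives the transport equation. Theorems \ref{t:band} and \ref{t:general} are proved in Section \ref{s:proof}, and Theorem \ref{t:stat} in Section \ref{s:stat}.

\section{Semiclassical preliminaries}\label{s:prelim}

We may assume $0\in\Omega$. Put $\Omega_1=\Omega$, $\Omega_2=\R^d\setminus\overline\Omega$, $c_1=1$, $c_2=c$, and $\sigma_j=\sqrt{c_j^2-|\eta|^2}$. We use the Weyl calculus and defect measures on $\R^d$ as in \cite[Chapters 4 and 5]{Zw}.

\subsection{Complex scaling}
Let $\vartheta$ be smooth and nondecreasing, zero exactly on $[0,R_0]$, and equal to a small constant $\vartheta_0$ near infinity, with $s\vartheta'(s)$ small. Deform $x\mapsto e^{i\vartheta(|x|)}x$ and conjugate by the square root of the Jacobian. Then $-\Delta$ becomes $-\dv G\nabla+V_0$ with $V_0\in C_c^\infty$. The symmetric matrix $G$ equals $e^{-2i\vartheta}(1+i|x|\vartheta')^{-2}$ on $\R x$ and $e^{-2i\vartheta}$ on $x^\perp$. Thus $\Re G\ge C^{-1}$, $\Im G<0$ for $|x|>R_0$, and $G=I$, $V_0=0$ for $|x|\le R_0$.

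Let $\mc H=L^2(\Omega_1)\oplus L^2(\Omega_2;\aleph c^2dx)$, with norm $\|\cdot\|$. For $h>0$ and $a_h\in C(\pO)$, let $P$ be the operator on $\mc H$ defined by the form
$$\int_{\Omega_1}\nabla u\cdot\nabla\bar v+\aleph\int_{\Omega_2}(G\nabla u\cdot\nabla\bar v+V_0u\bar v)-\frac ih\int_{\pO}a_hu\bar v,\qquad u,v\in H^1.$$
We use the following standard facts \cite{SZ,Sj1}, \cite[Section 4.5]{DZ}, valid for $|\arg\lambda|<\vartheta_0$. The operator $P-\lambda^2$ is Fredholm of index zero. If $a_h=h\lambda a$ and $f\in L^2_{\rm comp}(B(0,R_0))$, then the solutions of $(P-\lambda^2)u=f$ correspond bijectively to those of \eqref{e:general}, and agree with them in $B(0,R_0)$. (The correspondence involves only the exterior equation, and the boundary term is a compact perturbation of the form.) If $a=0$, the multiplicity of a resonance $\lambda$ is the algebraic multiplicity of the eigenvalue $\lambda^2$.

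\subsection{Notation and an energy estimate}
Put
$$A:=\frac{h^2P-1}{2h},\qquad\tau(\lambda):=\frac{h^2\lambda^2-1}{2h},\qquad E:=1+2h\omega\quad(\omega\in\R),$$
so that $2h(A-\omega)=h^2P-E$. The parameters are \emph{admissible} if $h+|h\omega|+\|a_h-a\|_\infty$ is small enough. Along sequences, this quantity is always assumed to tend to zero.

Let $(A-\omega)u=f$, $0\le\psi\le1$ and $|\nabla\psi|\le2/h$. Pair the equation with $\psi^2u$, take real parts, and use the trace inequality $h\|v\|^2_{L^2(\pO)}\le\e\|h\nabla v\|^2+C_\e\|v\|^2$. This gives
\begin{equation}\label{e:energy}
\|\psi h\nabla u\|^2\le C\|1_{\supp\psi}u\|^2+Ch^2\|f\|^2.
\end{equation}

\section{The billiard ball flow and escape functions}\label{s:billiard}

\subsection{Rays and the billiard flow}
Along a ray, $\frac d{ds}\big((x-x_0)\cdot\xi\big)=|\dot x|-(x-x_0)\cdot\nu\,|\dot\xi|$. Taking for $x_0$ the center of a circumscribed or an inscribed ball, we get
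\begin{equation}\label{e:virial}
\ell/R_{\rm out}-C\le\int|\dot\xi|\,ds\le\ell/R_{\rm in}+C.
\end{equation}
This proves \eqref{e:explicit}. Since $S=\ell+\int|\dot\xi|$, it also shows that $\ell\to\infty$ uniformly as $S\to\infty$.

By convexity, a chord through $\Omega$ is transversal at both ends. So the billiard ball map is a homeomorphism of $\{|\eta|<1\}$. It preserves $dS\,d\eta$, which is the flux of $dx\,d\xi$ through $\pO$. By Poincar\'e recurrence, almost every $q\in\Omega\times S^{d-1}$ is \emph{regular}, meaning that its trajectory $\varphi^t(q)$ has finitely many reflections in each bounded time interval. The flow $\varphi^t$ preserves $dq$.

Let $L(t,q)$ be the sum of $-\log|r|$ over the reflections between times $0$ and $t$, taken with the opposite sign if $t<0$. Then $L(t+s,q)=L(t,q)+L(s,\varphi^tq)$. If $w$ is finite, \eqref{e:virial} gives $|L(t,q)|\le C(1+|t|)$. Birkhoff's theorem then shows that $L(t,q)/t\to\Gamma(q)$ almost everywhere as $t\to\pm\infty$, and that $\int\Gamma\,dq=\int L(1,q)\,dq$. This is \eqref{e:eyring}.

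\subsection{Escape functions}
For smooth $b(x,\xi)$, write $b_\pm=b(x,\eta\pm\sigma\nu)$ and define continuous functions on $Y$ by
\begin{equation}\label{e:B}
Db:=\frac{b_+-b_-}{2\sigma},\qquad\mc Bb:=\frac{b_+-|r|^2b_-}{2\sigma}.
\end{equation}
At $\sigma=0$ these equal $\nu\cdot\partial_\xi b$ and $\nu\cdot\partial_\xi b+2wb$. The next lemma uses the duality between subsolutions and closed measures, familiar from Aubry--Mather theory \cite{Ma}.

\begin{lemma}\label{l:escape}
If $\gamma<\gamma_-$, there is a smooth $b>0$ with $(\xi\cdot\partial_x+2\gamma)b<0$ on $X$ and $\mc Bb>0$ on $Y$. If $\gamma>\gamma_+$, there is a smooth $b>0$ with both inequalities reversed.
\end{lemma}

\begin{proof}
Call a pair of finite nonnegative measures, $\mu$ on $X$ and $\pi$ on $Y$, \emph{closed} if $\int\xi\cdot\partial_xg\,d\mu=\int Dg\,d\pi$ for all smooth $g$. The choice $g=x\cdot\xi$ gives $\mu(X)=\int x\cdot\nu\,d\pi$, so a nonzero closed pair has $\mu\ne0$. We claim that it satisfies
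\begin{equation}\label{e:closed}
\gamma_-\mu(X)\le\int w\,d\pi\le\gamma_+\mu(X).
\end{equation}
Define $\tilde\pi$ by $\int g\,d\tilde\pi=\frac12\int\int_{-1}^1g(x,\eta+s\sigma\nu)\,ds\,d\pi$, so that $\int Dg\,d\pi=\int\nu\cdot\partial_\xi g\,d\tilde\pi$. Normalize $m=\mu+\tilde\pi$ to have mass one. Choose $\theta=d\mu/dm$ equal to $0$ off $X$ and to $1$ on $\Omega\times S^{d-1}$. Then $m$ is a stationary solution of the continuity equation for the bounded Borel field $(\theta\xi,-(1-\theta)\nu)$.

By the superposition principle \cite[Theorem 8.2.1]{AGS}, for each $S$ there is a probability measure on the integral curves $[0,S]\to\R^{2d}$ of this field whose marginal at every time is $m$. Almost every such curve is a ray. The expected length is $S\mu(X)$ and the expected loss is $S\int w\,d\pi$. Letting $S\to\infty$ gives \eqref{e:closed}.

Let $\gamma<\gamma_-$. The set $\{(F_1,F_2)\in C(X)\times C(Y):F_1>\gamma,\ F_2>-w\}$ is open and convex. Suppose it misses the subspace $\{(-\xi\cdot\partial_xg,Dg)\}$. By Hahn--Banach, some nonzero pair $(\mu,\pi)$ annihilates the subspace and is positive on the set. The set is stable under adding nonnegative functions, so $\mu,\pi\ge0$ and the pair is closed. Taking $F_1=\gamma+1/n$, $F_2=1/n-\min(w,n)$ and $n\to\infty$ gives $\gamma\mu(X)\ge\int w\,d\pi$, contrary to \eqref{e:closed}.

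Hence some $g$ has $\xi\cdot\partial_xg+\gamma<0$ and $Dg+w>0$. Since $|r|^2=e^{-4\sigma w}$, the function $\mc B(e^{2g})$ has the sign of $Dg+w$. So $b=e^{2g}$ works.

If $\gamma>\gamma_+$, then $w$ is finite. Indeed, regular trajectories passing near a zero of $r$ would have arbitrarily large loss at any given length. We may then repeat the argument with the set $\{F_1<\gamma,\ F_2<-w\}$.
\end{proof}

\subsection{Dynamics in smooth strictly convex domains}
\begin{lemma}\label{l:compare}
If $\pO$ is smooth and $Q>0$, then \eqref{e:compare} holds. If also $w$ is finite, then $\gamma_+^G<\infty$.
\end{lemma}

\begin{proof}
By \cite[Section 5.1]{G1}, a chord with small $\sigma$ has length $(2+o(1))\sigma/Q$, and the next value of $\sigma$ is $\sigma+O(\sigma^2)$. So $\mathfrak r_N\to wQ$ at $S^*\pO$, and reflections cannot accumulate within a finite length. In particular, $\mathfrak r_1$ is bounded if $w$ is.

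Suppose a ray has $x\in\pO$, $|\xi|=1$ and $\xi\cdot\nu\ne0$ at $s_0$. Near $s_0$, the functions $-\dist(x,\pO)$ and $|\xi|^2$ are monotone in opposite directions, and both are maximal at $s_0$. This forces $\theta=1$ on one side of $s_0$ and $\theta=0$ on the other. Hence a ray is either an ordinary billiard trajectory or lies in $S^*\pO$. In the second case, differentiating $\xi\cdot\nu=0$ gives $|\dot\xi|=Q|\dot x|$, so $\mc L=\int wQ\,d\ell$. In both cases $\ell\inf\mathfrak r_N-C_N\le\mc L\le\ell\sup\mathfrak r_N+C_N$, and \eqref{e:compare} follows.
\end{proof}

\section{Microlocal analysis near the boundary}\label{s:boundary}

\subsection{Growth away from the boundary}
Let $\delta$ be the signed distance to $\pO$, positive outside. It is convex and $1$-Lipschitz. We use Lieberman's regularized distance \cite{Li}. Let $\psi$ be a smooth even probability density supported in the unit ball, and put $\mc G(x,s)=\int\delta(x+sy/2)\psi(y)dy$. Since $|\partial_s\mc G|\le\frac12$, the equation $\rho=\mc G(x,\rho)$ defines a function $\rho(x)$, smooth off $\pO$, with $|\rho-\delta|\le|\rho|/2$. Its epigraph is $\{\mc G(x,s)\le s\}$, so $\rho$ is convex.

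Let $x_0\in\pO$ be nearest to $x$. We have $\delta(y)=(y-x_0)\cdot\nu(x_0)+O(|y-x_0|^{1+\alpha})$. Rescaling by $|\delta(x)|$ and using the implicit function theorem gives, on bounded sets,
\begin{equation}\label{e:rho}
\nabla\rho(x)=\nu(x_0)+O(|\rho|^\alpha),\qquad\nabla^k\rho=O(|\rho|^{1+\alpha-k})\quad(k\ge2).
\end{equation}
Fix a smooth $\zeta:\R\to[0,1]$ with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$. Put
$$\zeta_j:=\zeta((-1)^j\rho/h),\qquad m_R(u):=h^{-1}\|1_{|\delta|<Rh}u\|^2.$$
Note that $\nabla\zeta_j$ is supported in $|\delta|\le3h$. We write $\chi_0$ for a nonnegative cutoff in $C_c^\infty(B(0,R_0))$ equal to one near $\overline\Omega$. For a related estimate on Dirichlet eigenfunctions in smooth domains, see \cite{HT}.

\begin{lemma}\label{l:growth}
If $(A-\omega)u=f$ with admissible parameters, then for all $R\ge1$,
$$m_R(u)\le CR^4\big(m_4(u)+\|u\|^2+\|f\|^2\big).$$
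\end{lemma}

\begin{proof}
Let $v=\chi_0\zeta_ju$ and $hg=(-h^2\Delta-c_j^2E)v$. For real $\phi$, smooth near $\supp v$, the Morawetz identity reads
\begin{equation}\label{e:mor}
h^2\int\Big(2\nabla^2\phi(\nabla v,\nabla\bar v)-\tfrac12\Delta^2\phi\,|v|^2\Big)=\Re\int g\,\overline{(2\nabla\phi\cdot h\nabla v+h\Delta\phi\,v)}.
\end{equation}
Put $t=|\rho|$ and $\beta=\alpha/2$. Take $\phi=\phi_0(\rho)$, where, on the values of $\rho$ on $\supp v$,
$$\phi_0''=ht^{-2}+t^{\beta-1}=:\sum_{p\in\{2,1-\beta\}}k_pt^{-p},\qquad0\le\phi_0'\le C.$$
This is possible because $h\le t\le C$ there. Then $|\nabla\phi|+h|\Delta\phi|\le C$. By \eqref{e:energy}, the right side of \eqref{e:mor} is at most $C(m_4(u)+\|u\|^2+\|f\|^2)$.

Convexity of $\rho$ gives $\nabla^2\phi\ge\phi_0''\,\nabla t\otimes\nabla t$. From \eqref{e:rho},
$$\Delta^2\phi=\sum_pk_p\big(p(p+1)+O(t^\beta)\big)t^{-p-2}.$$
Here the term $\phi_0'\Delta^2\rho=O(t^{\alpha-3})$ is part of the error for $p=1-\beta$. Expanding $\int t^{-p}|\nabla t\cdot\nabla v-\frac{p+1}{2t}v|^2\ge0$ and integrating by parts gives the Hardy inequality
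$$\int t^{-p}|\nabla t\cdot\nabla v|^2\ge\int\Big(\frac{(p+1)^2}4-Ct^\alpha\Big)t^{-p-2}|v|^2.$$
So, for a small fixed $t_0$, the left side of \eqref{e:mor} is at least
$$h^2\sum_pk_p\int\Big(\frac{p+1}2-Ct^\beta\Big)t^{-p-2}|v|^2\ge h^3\int_{t\le t_0}t^{-4}|v|^2-Ch^2\|v\|^2.$$
This proves the lemma when $2Rh\le t_0$. Otherwise $m_R(u)\le h^{-1}\|u\|^2\le CR\|u\|^2$.
\end{proof}

\subsection{Boundary profiles}
In the rest of this section, $I\subset\R$ is an open interval and $u=u_h(t)$ is a sequence such that
\begin{equation}\label{e:S}
\begin{gathered}
(A-\omega-i\partial_t)u=f,\qquad u,\ \partial_tu,\ f\text{ are bounded in }L^2_{\rm loc}(\R;\mc H),\\
1_{\Omega_2}f\to0\text{ in }L^2_{\rm loc}(\R;\mc H),\qquad1_{\Omega_1}f\to0\text{ in }L^2_{\rm loc}(I;\mc H).
\end{gathered}
\end{equation}
We pass to subsequences freely. We also assume that
\begin{equation}\label{e:layer}
m_4(u(t))\text{ is bounded in }L^1_{\rm loc}(\R).
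\end{equation}
Lemma \ref{l:layer} will show that \eqref{e:layer} follows from \eqref{e:S}.

The functions $t\mapsto u(t)$ are equicontinuous. So we may assume that $1_{\Omega_j}u(t)$ has a defect measure $\mu_j^t$ for every $t$, continuous in $t$. Put $P_j=-h^2\dv G\nabla+h^2V_0-c_j^2E$. By \eqref{e:energy} and \eqref{e:layer}, both $(1_{\Omega_j}-\zeta_j)u$ and $P_j\zeta_ju$ are $O(h^{1/2})$ in $L^2_{\rm loc}(\R;L^2)$. The operator $P_j$ is elliptic off $\{|x|\le R_0,\,|\xi|=c_j\}$, uniformly at infinity. Hence
\begin{equation}\label{e:mass}
\supp\mu_j^t\subset\{x\in\overline{\Omega_j},\ |x|\le R_0,\ |\xi|=c_j\},\qquad\mu_j^t(\R^{2d})=\lim\|u(t)\|^2_{L^2(\Omega_j)}.
\end{equation}

For $z=(t,x)\in\R\times\pO$, put $u^z(y)=u(t,x+hy)$ and $dz=dt\,dS(x)$. By Fubini's theorem,
$$\int_{\pO}\int_{|y|<R}|u^z|^2\,dy\,dS\le CR^{d-1}m_R(u(t)),$$
and similarly for $\nabla u^z$. Lemma \ref{l:growth} and \eqref{e:energy} then show that $z\mapsto u^z$ is bounded in $L^2_{\rm loc}(dz;\mc X)$, where $\mc X:=\la y\ra^{d+3}H^1(\R^d)$.

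\begin{lemma}\label{l:profile}
There are a measure $\varpi\ge0$ on $\R\times T^*\pO$, finite over bounded time intervals, and a measurable family of continuous functions $W=W_{t,x,\eta}:\R\to\mathbb C^2$ with the following properties. Write $W_1'=W'(0-)$ and $W_2'=W'(0+)$.
\begin{enumerate}
\item For $\varpi$-almost every $(t,x,\eta)$,
$$W''+\sigma_j^2W=0\ \text{ for }(-1)^js>0,\qquad W_1'-\aleph W_2'=ia(x)W(0),\qquad|W(0)|^2+|W_1'|^2=1,$$
and both components of $U(y):=e^{i\eta\cdot y}W(y\cdot\nu(x))$ lie in $\mc X$.
\item Let $\mc Q_z^h$ be Hermitian forms on $\mc X$ that vanish for $t$ outside a fixed bounded set. Suppose they converge in norm, uniformly in $z$, to a norm continuous family of compact forms $\mc Q_z$. Then
$$\int\mc Q^h_z(u^z)\,dz\to\int\mc Q_z(U)\,d\varpi,$$
where $\mc Q_z(U)$ is summed over the two components.
\end{enumerate}
\end{lemma}

If $\aleph=0$, we first extend $u$ by setting $u((1+s)x)=\psi(s)u((1-s)x)$ for $x\in\pO$, with a cutoff $\psi$. The profiles are then defined for $s\le0$ only, and $\mc Q_z$ must involve only the half space $y\cdot\nu\le0$. The proof is the same.

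\begin{proof}
We use operator valued defect measures \cite{Ge}. By weak compactness, there are a Radon measure $m$ and nonnegative operators $M(z)$ of trace one on $\mc X$ such that the limit in (2) is $\int\tr(\mc Q_zM(z))\,dm$. Write $M(z)=\sum e_n\otimes e_n$ and $\mathbf U=(e_n)\in\mc X\otimes\ell^2$.

\emph{The equation.} For $\psi\in C_c^\infty(\R^d)$, consider the functional
$$\mathfrak l_x(e)=\int_{y\cdot\nu<0}(\nabla e\cdot\nabla\psi-e\psi)+\aleph\int_{y\cdot\nu>0}(\nabla e\cdot\nabla\psi-c^2e\psi)-ia(x)\int_{y\cdot\nu=0}e\psi.$$
The surfaces $h^{-1}(\pO-x)$ converge to $\nu(x)^\perp$ in $C^1_{\rm loc}$, uniformly in $x$. So the rescaled weak form of $h^2P-E$, tested against $\psi$, converges to $\mathfrak l_x$ in $\mc X^*$, uniformly in $x$. Its value at $u^z$ is $O(h^{1/2})$ in $L^2_{\rm loc}(dz)$, because $(h^2P-E)u=2h(f+i\partial_tu)$. Apply the limit formula to the forms $|\mathfrak l_x|^2$, cut off in $t$, for a countable dense set of $\psi$. It follows that, for $m$-almost every $z$, $\mathbf U$ is a weak solution of the flat transmission problem. By elliptic regularity, $\mathbf U$ is continuous and is smooth up to the plane from each side, and $\|\mathbf U(0)\|+\|\partial_\nu\mathbf U(0-)\|\le C$.

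\emph{Translation invariance.} Write $\pO$ locally as a graph $x=(x',\phi(x'))$. The shift $x'\mapsto x'+hv'$ preserves $dS$ up to a factor $1+o(1)$. It replaces $u^z$ by its translate by $v(x)+o(1)$, where $v(x)=(v',\nabla\phi\cdot v')$. Conjugating a compact form by a translation is norm continuous in the translation. Changing variables in $\int\mc Q_z(u^z)dz$ therefore shows that $M(z)$ is invariant under translations tangent to $\pO$ at $x$, for almost every $z$. Equivalently, $\la\mathbf U(y+v),\mathbf U(y'+v)\ra_{\ell^2}$ is independent of $v\perp\nu$.

\emph{Decomposition.} By Stone's theorem, $\mathbf U(y+v)=e^{iv\cdot\hat\eta}\mathbf U(y)$ for $v\perp\nu$, where $\hat\eta$ is a commuting self-adjoint tuple on the closed span of the values of $\mathbf U$. The joint spectral measure of the two vectors $\mathbf U(0)$ and $\partial_\nu\mathbf U(0-)$ is a nonnegative $2\times2$ matrix of measures in $\eta$. Let $\varpi_z$ be its trace. Taking a square root, write its density as the Gram matrix of two vectors $W(0),W_1'\in\mathbb C^2$. Let $W$ solve the equations in (1) with these data.

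On each bounded spectral subspace of $\hat\eta$, the function $\mathbf U(s\nu)$ solves the same equations with $\hat\eta$ in place of $\eta$. By uniqueness for this ordinary differential equation, and monotone convergence,
$$\int\|U\|^2_{\mc X}\,d\varpi_z=1,\qquad M(z)=\int U\otimes U\,d\varpi_z.$$
The construction is measurable in $z$, since the spectral measures are Fourier transforms of correlations determined by $M(z)$. Put $d\varpi=d\varpi_z\,dm(z)$.
\end{proof}

\subsection{Flux formula}
For a function $F(p)$, write $[F]_\sigma=(F(\sigma)-F(-\sigma))/(2\sigma)$ if $\sigma>0$, and $[F]_0=F'(0)$.

\begin{lemma}\label{l:flux}
Let $b\in C_c^\infty(\R\times B(0,R_0)\times\R^d)$ be real, and supported in $t\in I$ if $j=1$. Then
\begin{equation}\label{e:flux}
\iint(c_j^2\partial_t+\xi\cdot\partial_x)b\,d\mu_j^t\,dt=\frac{(-1)^{j-1}}2\int_{|\eta|\le c_j}\Big[b(t,x,\eta+p\nu)\,|W_j'+ipW(0)|^2\Big]_{\sigma_j}d\varpi.
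\end{equation}
\end{lemma}

\begin{proof}
Let $B$ be the Weyl quantization of $b$. Let $v=\chi_0\zeta_ju$, with $\chi_0=1$ also near the spatial support of $b$. Integrating $\frac d{dt}\la Bv,v\ra$ over $\R$ shows that the left side of \eqref{e:flux} is the limit of
\begin{equation}\label{e:comm}
h^{-1}\Im\iint[-h^2\Delta,\zeta_j]u\cdot\overline{Bv}\,dx\,dt.
\end{equation}
The integrand is supported in $|\delta|\le3h$ and has $L^1$ norm $O(h)$.

For $x\in\pO$, let $\Theta_x(y)=\psi_1(|y_T|)\psi_2(y\cdot\nu)$, where the $\psi_i$ are cutoffs with $\int_{\R^{d-1}}\psi_1(|y'|)dy'=1$ and $\psi_2=1$ on $[-4,4]$. Then $h^{1-d}\int\Theta_x((x'-x)/h)\,dS(x)\to1$ uniformly for $|\delta(x')|\le3h$. Insert this factor in \eqref{e:comm} and rescale. The result is $\int\mc Q^h_z(u^z)dz+o(1)$, where $\mc Q_z^h$ converges in norm, uniformly in $z$, to
$$\mc Q_z(e)=\Im\int\Theta_x\,[-\Delta,\zeta^0]e\cdot\overline{b(t,x,D_y)(\zeta^0e)}\,dy,\qquad\zeta^0=\zeta((-1)^jy\cdot\nu).$$
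Indeed, $\zeta_j(x+hy)\to\zeta^0$ in $C^2_{\rm loc}$ by \eqref{e:rho}, and the rescaled kernels of $B$ converge and decay rapidly off the diagonal. The form $\mc Q_z$ is compact because $b(t,x,D_y)$ is smoothing. By Lemma \ref{l:profile}, it remains to compute $\mc Q_z(U)$.

Put $\widetilde W=\zeta((-1)^js)W$ and $\mathfrak b(p)=b(t,x,\eta+p\nu)$. The function $k=(D_s^2-\sigma_j^2)\widetilde W$ has compact support, and
$$\mc Q_z(U)=\Im\int k\cdot\overline{\mathfrak b(D_s)\widetilde W}\,ds.$$
If $|\eta|>c_j$, then $\widetilde W$ decays exponentially, because $U\in\mc X$. So $\mc Q_z(U)=0$ by self-adjointness.

Let $|\eta|\le c_j$, and take upper signs for $j=1$. As $\widetilde W$ is supported in $\mp s>0$, its Fourier transform is $\hat k(p)/((p\pm i0)^2-\sigma_j^2)$. By the Plemelj formula, $\mc Q_z(U)=\pm\frac12[\mathfrak b|\hat k|^2]_{\sigma_j}$, also when $\sigma_j=0$. Finally, $\widetilde W-1_{\mp s>0}W$ has compact support. Hence $\hat k(p)=\pm(W_j'+ipW(0))$ modulo a smooth multiple of $p^2-\sigma_j^2$, which does not change the bracket.
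\end{proof}

\subsection{The exterior region}
\begin{lemma}\label{l:out}
For $j=2$ and any real $b\in C_c^\infty(\R^{1+2d})$, formula \eqref{e:flux} holds for $b^2$ with $\ge$ in place of $=$. Moreover, $W_2'=i\sigma_2W(0)$ almost everywhere.
\end{lemma}

\begin{proof}
By a partition of unity $\chi_1^2+\chi_2^2=1$ in $x$ and Lemma \ref{l:flux}, it is enough to prove the inequality when $b$ vanishes near $\overline\Omega$. With $v=\zeta_2u$, we then have, modulo $o(1)$ in $L^1(dt)$,
$$c^2\tfrac d{dt}\|Bv\|^2_{L^2}=2c^2\Re\la(\partial_tB)v,Bv\ra+h^{-1}\Im\la[B,P_2]v,Bv\ra+h^{-1}\Im\la P_2Bv,Bv\ra.$$
The last term is at most $Ch\|Bv\|^2$, since $\Im G\le0$. On $\supp\mu_2^t$, the matrix $G-I$ vanishes to infinite order. Integrating in $t$ gives $\iint(c^2\partial_t+\xi\cdot\partial_x)b^2\,d\mu_2^tdt\ge0$, as required.

For the second claim there are three cases. If $|\eta|>c$, it holds because $W$ cannot grow exponentially.

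Let $|\eta_0|<c$ and $\xi_0=\eta_0-\sigma_2\nu(x_0)$. By convexity, the half line $(t_0-c^2s,x_0-s\xi_0,\xi_0)$, $s>0$, does not meet $\overline\Omega$. Choose $b$ supported in a thin tube around it, with $b(t_0,x_0,\xi_0)\neq0$. Make $b$ constant along $c^2\partial_t+\xi\cdot\partial_x$, except where we cut it off, namely just inside $\Omega$ and in $|x|>R_0$. By \eqref{e:mass}, the left side of the inequality is zero. Thus
$$0\ge\int b^2(t,x,\eta-\sigma_2\nu)\,|W_2'-i\sigma_2W(0)|^2\,\frac{d\varpi}{4\sigma_2},$$
which proves the claim near $(t_0,x_0,\eta_0)$.

For $|\eta|=c$, let $\delta_n$ be mollifications of $\delta$. They are convex, and $\nabla\delta_n\to\nu$ uniformly on $\pO$. Apply \eqref{e:flux} to
$$b=\psi(t)\chi_0(x)\,\e\tanh(\xi\cdot\nabla\delta_n/\e),\qquad\psi\ge0,$$
cut off at large $\xi$. Since $\nabla^2\delta_n\ge0$, the left side is at least $-C\e$, uniformly in $n$. For $F\ge0$, the bracket $[\e\tanh(p/\e)F]_{\sigma_2}$ is nonnegative, and it equals $F(0)$ if $\sigma_2=0$. Letting $n\to\infty$ gives $\int_{|\eta|=c}\psi|W_2'|^2d\varpi\le2C\e$. Now let $\e\to0$.
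\end{proof}

\subsection{The transport equation}
From now on we write $\mu^t=\mu_1^t$.

\begin{lemma}\label{l:transport}
There is a Radon measure $\pi\ge0$ on $\R\times Y$ such that
\begin{equation}\label{e:transport}
\iint(\partial_t+\xi\cdot\partial_x)b\,d\mu^t\,dt=\int\mc Bb\,d\pi,\qquad b\in C_c^\infty(I\times\R^{2d}).
\end{equation}
If $I=\R$ and $\mu^t\equiv0$, then $\varpi=0$.
\end{lemma}

\begin{proof}
Lemmas \ref{l:profile} and \ref{l:out} give $W_1'=iZW(0)$, so $W(0)\ne0$. For $|\eta|>1$, decay as $s\to-\infty$ gives $W_1'=-i\sigma W(0)$, which contradicts \eqref{e:lop}. So $\varpi$ is carried by $\R\times Y$. There $|W_1'\pm i\sigma W(0)|=|Z\pm\sigma||W(0)|$, and \eqref{e:flux} becomes \eqref{e:transport} with
$$\pi=\tfrac12|Z+\sigma|^2|W(0)|^2\varpi.$$
For the last claim, take $b=\psi(t)(R_0+x\cdot\xi)$ near $X$, with $\psi\ge0$. Since $|r|\le1$, we have $\mc Bb\ge Db=\psi\,x\cdot\nu$. As $x\cdot\nu>0$, it follows that $\pi=0$, and hence $\varpi=0$.
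\end{proof}

\begin{lemma}\label{l:layer}
For admissible parameters, $m_4(u)\le C(\|u\|^2+\|(A-\omega)u\|^2)$. In particular, \eqref{e:S} implies \eqref{e:layer}.
\end{lemma}

\begin{proof}
Otherwise there is a sequence with $m_4(u)=1$ and $\|u\|+\|(A-\omega)u\|\to0$. Viewed as constant in $t$, it satisfies \eqref{e:S} with $I=\R$ and \eqref{e:layer}, and $\mu^t\equiv0$. So $\varpi=0$. But $m_4(u)\le C\int_{\pO}\int_{|y|<5}|u^z|^2dy\,dS$, where for $\aleph=0$ we integrate only over $x+hy\in\Omega$. The inner integral is a compact form on $\mc X$. Lemma \ref{l:profile} gives $m_4(u)\to0$, a contradiction.
\end{proof}

\begin{lemma}\label{l:prop}
Let $I=\R$ and let $w$ be finite. Let $q$ be regular, and suppose $s$ is not one of its reflection times. Then, for all Borel sets $\mc O$ in a neighborhood of $q$ that depends only on $q$ and $s$,
$$\mu^s(\varphi^s\mc O)=\int_{\mc O}e^{-2L(s,\cdot)}\,d\mu^0.$$
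\end{lemma}

\begin{proof}
Over $\Omega$, \eqref{e:transport} is free transport. So it suffices to treat one reflection, between nearby times $t_0<t_1$. Near the reflection, the maps
$$(t,x,\eta)\mapsto(x+(t_0-t)\xi_+,\xi_+),\qquad(t,x,\eta)\mapsto(x+(t_1-t)\xi_-,\xi_-)$$
are homeomorphisms onto open subsets of $\Omega\times S^{d-1}$. Use \eqref{e:transport} on $[t_0,t_1]$ with $b=b_0(x-t\xi,\xi)$ supported near the incoming line. This $b$ vanishes over $\overline\Omega$ at time $t_1$, so the first map carries $\pi/(2\sigma)$ to $\mu^{t_0}$. Using the outgoing line in the same way, the second map carries $|r|^2\pi/(2\sigma)$ to $\mu^{t_1}$.
\end{proof}

\section{Resonance free regions}\label{s:proof}

\begin{lemma}\label{l:resolvent}
Fix $K,\e>0$. For admissible parameters and $|\gamma|\le K$,
$$\|u\|\le C\|(A-\omega+i\gamma)u\|+C\|1_\Omega u\|.$$
The last term may be omitted if $\dist(\gamma,[\gamma_-,\gamma_+])\ge\e$.
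\end{lemma}

\begin{proof}
If either claim fails, we find a fixed $\gamma$ and a sequence with $\|u\|=1$ and $(A-\omega+i\gamma)u\to0$, such that either $1_\Omega u\to0$ or $\gamma\notin[\gamma_-,\gamma_+]$. Then $e^{-\gamma t}u$ satisfies \eqref{e:S} with $I=\R$, and $\mu_j^t=e^{-2\gamma t}\mu_j^0$.

In the first case $\mu^0=0$. In the second, apply \eqref{e:transport} to $\psi(t)b$, with $0\le\psi\not\equiv0$ and $b$ from Lemma \ref{l:escape}:
$$\int\psi e^{-2\gamma t}dt\int(\xi\cdot\partial_x+2\gamma)b\,d\mu^0=\int\psi\,\mc Bb\,d\pi.$$
The functions $(\xi\cdot\partial_x+2\gamma)b$ and $\mc Bb$ have strictly opposite signs, so again $\mu^0=0$.

By Lemma \ref{l:transport}, $\varpi=0$. Now apply Lemma \ref{l:out} with $b^2=\psi(t)^2e^{-Nx\cdot\xi}$ near $\supp\mu_2^0$, where $N>2\gamma$. This gives $(2\gamma-N)\int e^{-Nx\cdot\xi}d\mu_2^0\ge0$, so $\mu_2^0=0$. By \eqref{e:mass}, $\|u\|\to0$, a contradiction.
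\end{proof}

\begin{proof}[Proof of Theorem \ref{t:general}]
Take $h=1/\Re\lambda$ and $a_h=h\lambda a$. Then $P-\lambda^2=2h^{-1}(A-\tau(\lambda))$, with $\Im\tau(\lambda)=\Im\lambda$ and $\Re\tau(\lambda)=O(h)$. Lemma \ref{l:resolvent} gives $\|u\|\le Ch\|(P-\lambda^2)u\|$. Since $P-\lambda^2$ has index zero, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:band}]
By self-adjointness, there are no resonances with $\Im\lambda>0$. So the first claim is the case $a=0$ of Theorem \ref{t:general}. We proved \eqref{e:explicit} and \eqref{e:compare} in Section \ref{s:billiard}. For the logarithmic region, there is nothing to add if $\gamma_+=\infty$. Otherwise $w$ is finite, so $\gamma_+^G<\infty$. Then \cite[Theorem 1]{G1} confines the resonances in that region to a fixed strip, where the first claim applies.
\end{proof}

\section{Distribution of resonances for transparent obstacles}\label{s:stat}

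In this section $a_h=a=0$ and \eqref{e:noBrewster} holds. By Theorem \ref{t:band} we may take $K=\gamma_++1$. Let $\Lambda_h$ be the resonances with $\Im\lambda\ge-K$ and $h^{-1}\le\Re\lambda<h^{-1}+h^{-3/4}$, and put
$$n_h:=(2\pi h)^{-d}|\Omega||S^{d-1}|h^{1/4}.$$
Since $\Im G\le0$,
\begin{equation}\label{e:diss}\Im\la Au,u\ra\le Ch\|u\|^2.\end{equation}
Fix a real $\psi_\e\in C_c^\infty(B(0,\e))$ with $L^2$ norm one, and let $\Phi=\Phi_{x_0,\xi}=\psi_\e(x-x_0)e^{ix\cdot\xi/h}$. By Plancherel's theorem,
\begin{equation}\label{e:frame}
\|v\|_{L^2}^2=(2\pi h)^{-d}\iint|\la v,\Phi_{x_0,\xi}\ra_{L^2}|^2dx_0\,d\xi.
\end{equation}
The shells $\Sigma_\pm=\{1\mp h^{1/3}\le|\xi|\le1+h^{1/4}\pm h^{1/3}\}$ satisfy $(2\pi h)^{-d}|\Omega||\Sigma_\pm|\sim n_h$.

\subsection{The lower bound}
We use a contour argument in the spirit of \cite{TZ,St}. It needs two a priori bounds from black box scattering \cite{Sj1,TZ}; see \cite[Remark 2.4 and Theorem 3.2]{LSW} for penetrable obstacles. For some $n$, and in a fixed small neighborhood of $h\tau=0$, the operator $A$ has $O(h^{-n})$ eigenvalues, and
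\begin{equation}\label{e:TZ}
\|1_\Omega(A-\tau)^{-1}1_\Omega\|\le\exp(h^{-n-1})\quad\text{if }\dist(\tau,\operatorname{Spec}A)\ge h^n.
\end{equation}

\begin{lemma}\label{l:lower}
$\liminf_{h\to0}\#\Lambda_h/n_h\ge1$.
\end{lemma}

\begin{proof}
Let $\mc E$ be the sum of the generalized eigenspaces of $A$ for $\tau(\Lambda_h)$. We claim that
\begin{equation}\label{e:close}
\dist(\Phi_{x_0,\xi},1_\Omega\mc E)\to0\quad\text{uniformly for }\delta(x_0)\le-4\e,\ \xi\in\Sigma_-.
\end{equation}
Given this, let $\Pi$ be the orthogonal projection onto $1_\Omega\mc E$. Then \eqref{e:frame} gives
$$\#\Lambda_h\ge\tr\Pi=(2\pi h)^{-d}\iint\|\Pi\Phi\|^2dx_0\,d\xi\ge(1-C\e-o(1))n_h,$$
and the lemma follows.

It suffices to prove \eqref{e:close} along a subsequence of any sequence of parameters. Put $\omega=(|\xi|^2-1)/(2h)$ and $A_\omega=A-\omega$. Choose $T_\pm\in[\frac12h^{-1/2},h^{-1/2}]$ so that \eqref{e:TZ} holds for $A_\omega$ on the vertical sides of the rectangle $[-T_-,T_+]+i[-K,K]$. All eigenvalues of $A_\omega$ in this rectangle come from $\Lambda_h$. On the horizontal sides, $(\tau-A_\omega)^{-1}=O(1)$ by Lemma \ref{l:resolvent}.

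Let $\Psi(\tau)=\exp(-h\cosh(\tau/K))$. It tends to $1$ locally uniformly, and $|\Psi|\le\exp(-\frac h2\cosh(\Re\tau/K))$ for $|\Im\tau|\le K$. For $f$ bounded in $C_c^\infty(\R;\mc H)$, put $\hat f(\tau)=\int e^{it\tau}f(t)dt$ and
$$\mc R^\pm f(t)=\frac1{2\pi}\int_{[-T_-,T_+]\pm iK}e^{-it\tau}\Psi(\tau)(\tau-A_\omega)^{-1}\hat f(\tau)\,d\tau.$$
Then $\mc R^\pm f$ and $\partial_t\mc R^\pm f$ are $O(e^{\pm Kt})$. Also $(i\partial_t-A_\omega)\mc R^\pm f=f+o(1)$, locally uniformly in $t$.

For $|t|\le\e$, the packet $\Phi(t)=\Phi_{x_0+t\xi,\xi}$ is supported in $\Omega$, and $(i\partial_t-A_\omega)\Phi(t)=O(h)$ together with its $t$ derivatives. Let $\kappa\in C_c^\infty(-\e,\e)$ equal $1$ near $0$, and set $f_\pm=i1_{\pm t>0}\kappa'\Phi(t)$. Then $(i\partial_t-A_\omega)(\kappa\Phi)=f_-+f_++O(h)$, and so
\begin{equation}\label{e:sum}\mc R^+f_-(0)+\mc R^+f_+(0)=\Phi+o(1).\end{equation}

The function $\mc R^+f_+$ has source $o(1)$ for $t\le0$. By \eqref{e:diss}, $\limsup\|\mc R^+f_+(0)\|\le Ce^{-KS}$ for every $S>0$. Thus $\mc R^+f_+(0)\to0$.

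The function $\mc R^-f_-$ satisfies \eqref{e:S} with $I=(0,\infty)$. Let $b$ be given by Lemma \ref{l:escape} for $\gamma=K-\frac12>\gamma_+$. By \eqref{e:transport}, $M(t)=\int b\,d\mu^t$ satisfies $M'\ge-2\gamma M$ on $I$. Hence $M(0)\le e^{2\gamma t}M(t)\le Ce^{-t}$ for all $t>0$. Thus $1_\Omega\mc R^-f_-(0)\to0$.

Together with \eqref{e:sum}, these two facts give $\Phi=1_\Omega(\mc R^+-\mc R^-)f_-(0)+o(1)$. By the residue theorem, the right side is an element of $1_\Omega\mc E$ plus the integrals over the vertical sides. Those tend to zero, because $f_-$ is supported in $\Omega$ and the decay of $\Psi$ dominates \eqref{e:TZ}. This proves \eqref{e:close}.
\end{proof}

\subsection{The upper bound}
In Step 4 below we bound a reproducing kernel through its extremal property, as in Berman's proof of the local holomorphic Morse inequalities \cite{Be}.

\begin{lemma}\label{l:upper}
For every affine $F:\R\to\R$,
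$$\limsup_{h\to0}\frac1{n_h}\sum_{\lambda\in\Lambda_h}F(-\Im\lambda)_+\le\int F(\Gamma)_+\,dq.$$
\end{lemma}

\begin{proof}
\emph{Step 1: a trace identity.} Let $\lambda_1,\dots,\lambda_N$ be the elements of $\Lambda_h$ with $F(-\Im\lambda)>0$. Let $\tau_j=\tau(\lambda_j)$ and $\omega_j=\Re\tau_j$, and let $\mc E$ be the sum of the corresponding generalized eigenspaces. Note that $\Im\tau_j=\Im\lambda_j+O(h^{1/4})$, so $|\Im\tau_j|<K$ by Theorem \ref{t:band}.

Fix a large $T$ and a small $\varkappa>0$. Constants $C$ will not depend on $T$ or $\varkappa$. Put
$$\chi(t)=e^{-2K\sqrt{T^2+t^2}},\qquad g=\frac{\chi'}{2\chi}=-\frac{Kt}{\sqrt{T^2+t^2}}.$$
For $u\in\mc E$, write $u(t)=e^{-itA}u$, and give $\mc E$ the Hilbert norm
$$\|u\|_*^2=\int\chi(t)|u(t)|_\varkappa^2\,dt,\qquad|v|_\varkappa^2:=\|1_\Omega v\|^2+\varkappa\|v\|^2.$$
Integration by parts gives $\Im\la Au,u\ra_*=-\int g\chi|u(t)|^2_\varkappa dt$. So the imaginary part of $A|_{\mc E}$ has norm at most $K$.

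Choose an orthonormal basis $u_j$ of $\mc E$ in which $A$ is triangular, with diagonal $\tau_j$. The entries of $A$ above the diagonal are $2i$ times those of $\Im A$. Hence
\begin{gather}
\sum_j\|(A-\omega_j)u_j\|_*^2\le2\|\Im A\|_{HS}^2\le2K^2N,\label{e:schur}\\
\sum_jF(-\Im\tau_j)=\int F(g(t))\chi(t)\sum_j|u_j(t)|_\varkappa^2\,dt.\label{e:trace}
\end{gather}

\emph{Step 2: localization in time and space.} The functions $v_j=\chi^{1/2}e^{i\omega_jt}u_j(t)$ solve $(A-\omega_j+ig-i\partial_t)v_j=0$. In this step, norms are taken in $L^2(\R;\mc H)$. By \eqref{e:schur}, $\sum(\|v_j\|^2+\|\partial_tv_j\|^2)\le CN/\varkappa$.

Let $\psi\in C_c^\infty(-1,1)$ have $L^2$ norm one, and put $v_{j,s}=\psi((t-s)/\sqrt T)v_j$. Since $|g'|\le K/T$,
$$\|(A-\omega_j+ig(s)-i\partial_t)v_{j,s}\|\le CT^{-1/2}\|1_{|t-s|\le\sqrt T}v_j\|.$$
Take the Fourier transform in $t$. Use Lemma \ref{l:resolvent} at frequencies of size at most $h^{-1/2}$, and bound the other frequencies by $\partial_tv_{j,s}$. This gives
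$$\|v_{j,s}\|^2\le C1_{|g(s)|\le K-1/2}\|1_\Omega v_{j,s}\|^2+CT^{-1}\|1_{|t-s|\le\sqrt T}v_j\|^2+h\|\partial_tv_{j,s}\|^2.$$
Sum over $j$ and integrate with respect to $ds/\sqrt T$. For $T$ large and $h\le\varkappa$ small, we get $\sum\|v_j\|^2\le CN$. Now integrate only over those $s$ with $|g(s)|>K-\frac12$. For a constant $C_1$ depending on $K$, we get $\sum\|1_{|t|\ge C_1T}v_j\|^2\le CN/T+o(N)$. So \eqref{e:trace} yields
\begin{equation}\label{e:trace2}
\sum_jF(-\Im\lambda_j)\le\int_{|t|\le C_1T}F(g)_+\,\chi\sum_j\|1_\Omega u_j(t)\|_{\mc H}^2\,dt+CN(\varkappa+T^{-1}+o(1)).
\end{equation}

\emph{Step 3: localization in frequency.} Put $E_j=1+2h\omega_j$ and $\mathfrak n_j(u)=\|u\|+\|(A-\omega_j)u\|$. By Lemma \ref{l:layer} and \eqref{e:energy},
$$\|(1_\Omega-\zeta_1)u\|+\big\|(-h^2\Delta-E_j)\big(\psi_\e(\cdot-x_0)\zeta_1u\big)\big\|\le C_\e h^{1/2}\mathfrak n_j(u).$$
Off $\Sigma_+$ we have $||\xi|^2-E_j|\ge h^{1/3}/C$. So the region $\xi\notin\Sigma_+$ contributes at most $C_\e h^{1/3}\mathfrak n_j(u)^2$ to \eqref{e:frame} for $v=1_\Omega u$. By \eqref{e:schur}, with an error $o(N)$, we may replace $\sum_j\|1_\Omega u_j(t)\|^2$ in \eqref{e:trace2} by
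$$(2\pi h)^{-d}\iint_{\xi\in\Sigma_+}\mc K\,dx_0\,d\xi,\qquad\mc K(t,x_0,\xi):=\sum_j|\la1_\Omega u_j(t),\Phi\ra|^2=\max_{\|u\|_*\le1}|\la1_\Omega u(t),\Phi\ra|^2.$$

\emph{Step 4: the kernel.} By \eqref{e:diss}, any $u$ with $\|u\|_*\le1$ satisfies
\begin{equation}\label{e:pointwise}
\|u(t)\|^2\le C\int_{t-1}^t\|u(s)\|^2ds\le\frac C{\varkappa\chi(t)}.
\end{equation}
So $\mc K$ is bounded for $|t|\le C_1T$, uniformly in $h$ and $\e$. We claim that for every regular $q=(x_0,\xi_0)$,
\begin{equation}\label{e:kernel}
\limsup_{\e\to0}\ \limsup_{h\to0}\ \sup_{\xi\in\Sigma_+\cap\R_+\xi_0}\mc K(t,x_0,\xi)\le\Big(\int\chi(t+s)e^{-2L(s,q)}ds\Big)^{-1}.
\end{equation}
Fix $\e<|\delta(x_0)|$. Take a sequence along which $\mc K$ tends to the inner $\limsup$, which we call $\mc K_\e$. Let $u$ be the maximizers and $\omega=(|\xi|^2-1)/(2h)$. With $\phi_M$ a smooth probability density supported in $[-1/M,1/M]$, set
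$$\tilde u(s)=\int\phi_M(s')e^{i\omega(s+s')}u(t+s+s')\,ds'.$$
By \eqref{e:pointwise}, $\tilde u$ satisfies \eqref{e:S} with $f=0$. Let $\mu^s$ be its interior measure. Jensen's inequality and Fatou's lemma give
$$\int\chi(t+s)\mu^s(X)\,ds\le e^{2K/M}.$$
Since $\Phi\in C_c^\infty(\Omega)$ and $(A-\omega)\Phi=O_\e(1)$, the function $s\mapsto\la e^{i\omega s}u(t+s),\Phi\ra$ has bounded derivative near $0$. Hence $|\la\tilde u(0),\Phi\ra|\ge\mc K^{1/2}-O(1/M)$, uniformly in $h$. The packets $\Phi$ are microlocalized on $\mc O=\overline{B(x_0,\e)}\times\{\xi_0\}$. So the Cauchy--Schwarz inequality gives
$$\mu^0(\mc O)^{1/2}\ge\mc K_\e^{1/2}-O(1/M).$$
Let $e_\e(s)=\inf_{\mc O}e^{-2L(s,\cdot)}$ if Lemma \ref{l:prop} applies to $\mc O$ and $s$, and $e_\e(s)=0$ otherwise. Then $\mu^s(X)\ge e_\e(s)\mu^0(\mc O)$. Letting $M\to\infty$, we get $\mc K_\e\int\chi(t+s)e_\e(s)ds\le1$. As $\e\to0$, $e_\e(s)\to e^{-2L(s,q)}$ for almost every $s$. This proves \eqref{e:kernel}.

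\emph{Step 5: conclusion.} For $x_0\notin\overline\Omega$, $\mc K$ vanishes once $\e$ is small. Apply the reverse Fatou lemma as $h\to0$ and then as $\e\to0$. We obtain
\begin{equation}\label{e:final}
\sum_jF(-\Im\lambda_j)\le n_h(J_T+o(1))+CN(\varkappa+T^{-1}+o(1)),
\end{equation}
where
$$J_T=\iint\frac{F(g(t))_+\,\chi(t)}{\int\chi(t+s)e^{-2L(s,q)}ds}\,dq\,dt=\int\frac{\int F(g(t))_+\,\chi(t)e^{-2L(t,q)}dt}{\int\chi(t)e^{-2L(t,q)}dt}\,dq.$$
For the second equality, replace $q$ by $\varphi^t(q)$ and use the cocycle identity.

Put $t=Ts$. For almost every $q$, as $T\to\infty$,
$$\chi(t)e^{-2L(t,q)}=\exp\Big(-2T\big[K\sqrt{1+s^2}+\Gamma(q)s+o(1)(1+|s|)\big]\Big),$$
uniformly in $s$. Since $0\le\Gamma(q)<K$, the function $K\sqrt{1+s^2}+\Gamma(q)s$ grows linearly at infinity and has a unique minimum. At that minimum, $g=-Ks/\sqrt{1+s^2}=\Gamma(q)$. By Laplace's method and dominated convergence, $J_T\to\int F(\Gamma)_+dq$.

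Taking $F=1$ in \eqref{e:final}, with $\varkappa+T^{-1}$ small, shows that $\#\Lambda_h=O(n_h)$. So $N=O(n_h)$ for every $F$. Now divide \eqref{e:final} by $n_h$, and let $h\to0$, then $\varkappa\to0$, then $T\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:stat}]
Lemma \ref{l:lower} and Lemma \ref{l:upper} with $F=1$ give $\#\Lambda_h\sim n_h$. Lemma \ref{l:upper} with $F(s)=s$ and with $F(s)=K-s$ then gives $n_h^{-1}\sum_{\Lambda_h}(-\Im\lambda)\to\bar\gamma$. On $[0,K]$, a convex $F$ is a uniform limit of functions $F_0+\sum_i(F_i)_+$ with all $F_i$ affine. Hence
$$\limsup_{h\to0}n_h^{-1}\sum_{\lambda\in\Lambda_h}F(-\Im\lambda)\le\int F(\Gamma)\,dq.$$
Now sum over the windows $h=1/k_m$, where $k_{m+1}=k_m+k_m^{3/4}$, and use
$$\sum_{k_m\le k}n_{1/k_m}\sim(2\pi)^{-d}|\Omega||S^{d-1}|k^d/d.$$
This gives the three displayed statements. If the flow is ergodic, then $\Gamma=\bar\gamma$ almost everywhere, and the last statement follows by taking $F(s)=|s-\bar\gamma|$.
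\end{proof}

\appendix
\section{List of notation}
\begin{itemize}
\item[-] $X$, $Y$, $\sigma$, $Z$, $r$, $w$: phase spaces and reflection data -- Section 1, \eqref{e:w}
\item[-] $\ell$, $\mc L$, $\gamma_\pm$: length, loss, and extreme decay rates -- Definition \ref{d:ray}
\item[-] $\mc H$, $P$, $A$, $\tau(\lambda)$, $E$: the scaled problem -- Section \ref{s:prelim}
\item[-] $\varphi^t$, $L$, $\Gamma$: billiard flow, loss cocycle, and its average -- Section \ref{s:billiard}
\item[-] $D$, $\mc B$: boundary difference quotients -- \eqref{e:B}
\item[-] $\delta$, $\rho$, $\zeta_j$, $m_R$: distances, cutoffs, and layer mass -- Section \ref{s:boundary}
\item[-] $W$, $\varpi$, $\mu^t$, $\pi$: profiles and limit measures -- Lemmas \ref{l:profile} and \ref{l:transport}
\end{itemize}

\end{document}
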